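\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}\newcommand{\Sph}{\mathbb S}
\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newcommand{\J}{\mathcal J}\newcommand{\X}{\mathcal X}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks\emergencystretch=2em

\title{Singular minimizers of the fractional one-phase problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35R35. Secondary 35R11, 49Q20}
\keywords{Thin one-phase problem, singular minimizers, Lawson cones}

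\begin{document}

\begin{abstract}
We prove that the fractional one-phase free boundary problem has singular minimizing cones for every order $s\in(0,1)$, in all sufficiently large dimensions. This includes the thin one-phase problem, $s=1/2$. For all sufficiently small $s$ we find such a cone in $\R^7$, the critical dimension of the classical problem and the expected one for the fractional problem. To our knowledge, no singular minimizer was previously known for any order or dimension.
\end{abstract}
\maketitle

\section{Introduction}
We prove that minimizers of the fractional one-phase problem can have singular free boundaries, whatever the order, and that for small orders this happens in dimension seven.

\medskip

The problem was introduced by Caffarelli, Roquejoffre and Sire \cite{CRSi}. Let $L=(-\Delta)^s$, with kernel $c_{n,s}|z|^{-n-2s}$, and put
\[
 \langle u,\varphi\rangle=\frac{c_{n,s}}2\iint\frac{(u(x)-u(y))(\varphi(x)-\varphi(y))}{|x-y|^{n+2s}}\,dx\,dy,
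 \qquad [\varphi]^2=\langle\varphi,\varphi\rangle .
\]
The energy is $[u]^2+\Lambda|\{u>0\}|$. It is infinite on cones, so we work with its increments. Let $\X$ be the space of $u\in H^s_{\rm loc}(\R^n)$ with $\int|u|(1+|x|)^{-n-2s}dx<\infty$. For $u\in\X$ and compactly supported $\varphi\in H^s$ set
\[
 \J(u,\varphi)=[\varphi]^2+2\langle u,\varphi\rangle
 +\Lambda\int\big(\one_{\{u+\varphi>0\}}-\one_{\{u>0\}}\big)dx .
\]
A nonnegative $u$ is a \emph{minimizer} if $\J(u,\varphi)\ge0$ for all such $\varphi$. Its Caffarelli--Silvestre extension \cite{CS} then locally minimizes $\int|y|^{1-2s}|\nabla u|^2$ plus a multiple of the area of $\{u(\cdot,0)>0\}$. For $s=1/2$ this is the thin one-phase problem.

Flat free boundaries are regular \cite{DR,DSS}, and blow-ups at free boundary points are minimizers homogeneous of degree $s$. Let $n^*(s)\le\infty$ be the least dimension in which such a cone can be nonflat. Then $n^*(s)\ge3$, and the singular set has dimension at most $n-n^*(s)$; see \cite{DS,EKPSS}. These works leave open whether $n^*(s)$ is finite, that is, whether singularities occur at all.

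\medskip

For the classical functional of Alt and Caffarelli \cite{AC}, De Silva and Jerison \cite{DJ} found a singular minimizing cone in $\R^7$. There are none in dimensions up to four \cite{CJK,JS}, nor up to six by the recent preprint \cite{OAI}. For the fractional problem, Fern\'andez-Real and Ros-Oton \cite{FR} derived the stability inequality and showed that axially symmetric stable cones are flat for $n\le5$. Their numerical evidence points to seven as the critical dimension for every $s$.

The same existence question for the fractional perimeter of \cite{CRSa} was answered very recently. The Simons cone in $\R^8$ is minimizing for orders close to one by Novaga and Paolini \cite{NP}, and for all orders by del Pino and Wei \cite{dPW}. Palatucci \cite{Pal} proved that one of the Lawson cones of D\'avila, del Pino and Wei \cite{DDW} is minimizing in $\R^7$ for small orders. These proofs integrate over explicit sets. A one-phase cone also carries an $s$-harmonic function, for which no formula is available.

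\begin{theorem}\label{th:all}
For every $s\in(0,1)$ there is $n_0(s)$ with the following property. For each $n\ge n_0(s)$ there is a minimizer in $\R^n$, homogeneous of degree $s$, whose positivity set is $\{(x',x_n):|x_n|<\alpha|x'|\}$ for some $\alpha>0$. In particular $n^*(s)<\infty$.
\end{theorem}

\begin{theorem}\label{th:seven}
There is $s_*>0$ such that for $0<s<s_*$ there is a minimizer in $\R^7=\R^3\times\R^4$, homogeneous of degree $s$, whose positivity set is $\{(Y,Z):|Y|<\alpha_s|Z|\}$ for some $\alpha_s>0$. In particular $n^*(s)\le7$.
\end{theorem}

Both free boundaries have an isolated singularity at the origin. In every ball, each of these functions is the only minimizer with its exterior values.

Theorem~\ref{th:seven} uses one inequality from \cite{Pal}, stated in \eqref{eq:input}. Theorem~\ref{th:all} is independent of it. We do not determine the least singular dimension, and our $n_0(s)$ and $s_*$ are not explicit. Nor do we settle the corresponding question for the fractional perimeter, where \cite{Tsi,Pal} leave dimensions four to six open for small orders.

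\subsection*{Idea of the proof}
As in \cite{DJ}, we enclose the cone solution $U$ between a supersolution and a subsolution whose dilations converge to it (Section~\ref{sec:reduction}). We build them by composing $U$ with a map $p$ that displaces its free boundary. To evaluate $L(U\circ p)$ at $x$ we subtract $LU(p(x))=0$. The singular terms then cancel, and only rough information on $U$ is needed.

For small $s$, the function $U$ is close to an indicator. The first-order term of $L$ is the logarithmic Laplacian of \cite{CW}, and the curvature of order zero studied in \cite{Pal} appears. Its sign controls the barriers near their free boundaries. The interior can be corrected freely, since $L$ is then close to the identity on decaying perturbations (Section~\ref{sec:seven}).

In high dimension $|x'|^2$ behaves like a time variable, an idea of Perelman developed in \cite{Dav}. Running this time more slowly gives a supersolution, and running it faster gives a subsolution. A Gaussian interpolation makes this precise, uniformly up to the free boundary and at infinity. The subsolution must eventually close up, and we hide its tip under a second, explicit subsolution (Sections~\ref{sec:prelim} and~\ref{sec:sides}).

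\section{Reduction to strict barriers}\label{sec:reduction}
Multiplying $u$ by a constant changes $\Lambda$, so its value is immaterial. We fix $\Lambda=\Gamma(1+s)^2$, for which $t_+^s$ is a minimizer on $\R$. This is the standard flat solution, the blow-up of one-dimensional minimizers \cite{CRSi,EKPSS,FR}. One has $Lt_+^s=-\gamma t_-^{-s}$, where the right side is understood as zero for $t>0$ and $\gamma>0$. Hence, for bounded, compactly supported $0\le f\in H^s(\R)$,
\begin{align}
 2\gamma\int_{-\infty}^0|t|^{-s}f\,dt&\le[f]^2+\Lambda|\{t<0:f>0\}|,\label{eq:up}\\
 \Lambda|\{t>0:f\ge t^s\}|&\le[f]^2\qquad\text{if $f=0$ on $(-\infty,0)$}.\label{eq:down}
\end{align}

\subsection*{The sliding argument}
Let $V\in\X$ be continuous and nonnegative, $\Omega=\{V>0\}$, and $d=\operatorname{dist}(\cdot,\partial\Omega)$. We call $V$ a \emph{strict supersolution} in an open set $\cO$ if:
\begin{itemize}
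\item $\partial\Omega$ is smooth in $\cO$, and $V/d^s$ extends continuously from $\Omega$ to it, with boundary values less than one;
\item on each compact subset of $\cO$ one has $0<c\le LV\le Cd^{-s}$ in $\Omega$.
\end{itemize}
We call the boundary value of $V/d^s$ the \emph{boundary coefficient}. For a \emph{strict subsolution} it is greater than one, and $-LV$ replaces $LV$.

\begin{lemma}\label{lem:local}
Let $V$ be a strict supersolution or subsolution in $\cO$, and let $K\subset\cO$ be compact. There is $\delta>0$ such that every nonzero $\varphi\in H^s$ supported in $K$, with $0\le\varphi\le\delta$, satisfies the following.
\begin{enumerate}
\item If $V$ is a supersolution and $\varphi=0$ outside the $\delta$-neighborhood of $\Omega$, then $\J(V,\varphi)>0$.
\item If $V$ is a subsolution and $\varphi\le V$, then $\J(V,-\varphi)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\vartheta<1$ so that on $K$ the boundary coefficient is less than $\vartheta$ in the first case and greater than $1/\vartheta$ in the second. Choose $\epsilon>0$ with $\vartheta_1=\vartheta(1+\epsilon)^2<1$. We use Fermi coordinates $(t,p)$ along $\partial\Omega$, with $t>0$ in $\Omega$, and the cutoff $\eta$ of Lemma~\ref{lem:slice}. By Lemma~\ref{lem:pair}, $\langle V,\varphi\rangle=\int\varphi\,LV$.

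In the first case put $A=\{\varphi>0\}\setminus\Omega$. For small $\delta$ we have on $A$ that $\eta=1$, that the Jacobian lies between $(1+\epsilon)^{\pm1}$, and that $0\le-LV\le\vartheta\gamma|t|^{-s}$. The last bound follows by blowing up the integral for $LV$ at the boundary. Apply \eqref{eq:up} to $\eta\varphi$ on each normal line and integrate in $p$. This gives
\[
 \J(V,\varphi)\ge(1-\vartheta_1)\big([\varphi]^2+\Lambda|A|\big)+2c\int_\Omega\varphi-C\|\varphi\|_2^2 .
\]
Since $\|\varphi\|_2^2\le\delta\int_\Omega\varphi+\delta^2|A|$, the right side is positive for small $\delta$.

In the second case put $A=\{\varphi=V>0\}$. As $V\le\delta$ on $A$, this set lies close to $\partial\Omega$, and $\vartheta\eta\varphi\ge t^s$ on it. Now \eqref{eq:down} gives $\Lambda|A|\le\vartheta_1[\varphi]^2+C\|\varphi\|_2^2$. Therefore
$\J(V,-\varphi)\ge(1-\vartheta_1)[\varphi]^2+(2c-C\delta)\int\varphi>0$.
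\end{proof}

Write $V_\lambda(x)=\lambda^sV(x/\lambda)$.

\begin{proposition}\label{prop:slide}
Let $0\le U\in\X$ be homogeneous of degree $s$. Suppose that $\underline V\le U\le\overline V$, that $\underline V_\lambda,\overline V_\lambda\to U$ almost everywhere as $\lambda\to0$, and that:
\begin{enumerate}
\item $\overline V$ is a strict supersolution in $\R^n$ with $\overline V(0)>0$;
\item $\underline V=\max\{V^1,V^2\}$ vanishes near the origin, where each $V^i\in\X$ is continuous, nonnegative, and a strict subsolution in a neighborhood of $K_i=\{x\in\supp V^i:V^i(x)=\underline V(x)\}$.
\end{enumerate}
Then $\J(U,\varphi)>0$ for every nonzero compactly supported $\varphi\in H^s$.
\end{proposition}
\begin{proof}
Fix a ball $D$. The direct method gives a minimizer of $\J(U,\cdot)$ among functions vanishing outside $D$. Let $v$ be the sum of $U$ and any such minimizer. By truncation $v\ge0$. We show that $v=U$.

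If $V\ge U$, then $\varphi=(v-V)_+$ vanishes outside $D$ and $\langle v-V,\varphi\rangle\ge[\varphi]^2$. If $0\le V\le U$, the same holds for $\varphi=(V-v)_+$ with $V-v$ in place of $v-V$. The inequalities $\J(v,-\varphi)\ge0$ and $\J(v,\varphi)\ge0$ then give, respectively,
\begin{equation}\label{eq:submod}
 \J\big(V,(v-V)_+\big)\le0,\qquad \J\big(V,-(V-v)_+\big)\le0 .
\end{equation}

The set of $\lambda>0$ with $v\le\overline V_\lambda$ almost everywhere is closed. It contains all large $\lambda$: in that case $\overline D\subset\{\overline V_\lambda>0\}$, so $\J(\overline V_\lambda,\varphi)\ge[\varphi]^2$ for $\varphi\ge0$ vanishing outside $D$. It is also open. Indeed, if $\lambda_0$ belongs to it and $\lambda$ is close to $\lambda_0$, then
\[
 (v-\overline V_\lambda)_+\le(\overline V_{\lambda_0}-\overline V_\lambda)_+\one_D .
\]
After rescaling, Lemma~\ref{lem:local} and \eqref{eq:submod} force the left side to vanish. Letting $\lambda\to0$ gives $v\le U$.

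The set of $\lambda$ with $v\ge\underline V_\lambda$ is also closed and contains all large $\lambda$. If $\lambda_0$ belongs to it, then $(V^i_\lambda-v)_+\le(V^i_\lambda-\underline V_{\lambda_0})_+\one_D$. As $\lambda\to\lambda_0$ the right side tends to zero uniformly. It is eventually supported in any given neighborhood of $\lambda_0K_i$, since $V^i<\underline V$ on $\supp V^i\setminus K_i$. Lemma~\ref{lem:local} and \eqref{eq:submod} again give openness. Hence $v\ge U$.
\end{proof}

\subsection*{Homogeneous solutions}
Split $x=(Y,Z)\in\R^k\times\R^{n-k}$, and put $\alpha(x)=\arcsin(|Y|/|x|)$ and $C_\theta=\{\alpha<\theta\}$. If $U$ is homogeneous of degree $s$, radial integration gives, for $\xi\in\Sph^{n-1}$,
\[
 LU(\xi)=\operatorname{pv}\!\int_{\Sph^{n-1}}(U(\xi)-U(\xi'))\,\kappa(\xi\cdot\xi')\,d\xi'+(L|x|^s)(\xi)\,U(\xi),
 \qquad \kappa\asymp|\xi-\xi'|^{1-n-2s}.
\]
Let $\mu(\theta)$ be the first Dirichlet eigenvalue of this symmetric operator on $C_\theta\cap\Sph^{n-1}$. It is continuous in $\theta$ and tends to $+\infty$ as $\theta\to0$. It is simple, and its positive eigenfunction depends only on $\alpha$.

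If $\mu(\theta)=0$, the eigenfunction extends to a weak solution $U$ of $LU=0$ in $C_\theta$ that vanishes outside. We call $U$ a \emph{cone solution}. It is locally bounded \cite{DKP}. Off the vertex, $U/d^s$ is smooth up to $\partial C_\theta$ \cite{Gr,AR}, and positive there by Hopf's lemma. Its boundary coefficient is constant by symmetry and homogeneity. We estimate $U$ through the following observation.

\begin{lemma}\label{lem:ratio}
Let $U$ be a cone solution. Let $W=q_+^s$, where $q$ is a defining function of $C_\theta$, homogeneous of degree one and smooth near $\overline{C_\theta}\setminus\{0\}$. If $\Theta=U/W$ attains its maximum or its minimum at $x_0\in\overline{C_\theta}\setminus\{0\}$, then
\[
 c_{n,s}\int\frac{W(y)\,|\Theta(x_0)-\Theta(y)|}{|x_0-y|^{n+2s}}\,dy\le\Theta(x_0)\limsup_{C_\theta\ni x\to x_0}|LW(x)| .
\]
\end{lemma}
\begin{proof}
In $C_\theta$ we have the product rule
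\begin{equation}\label{eq:product}
 L(W\Theta)(x)=\Theta(x)LW(x)+c_{n,s}\operatorname{pv}\!\int\frac{W(y)(\Theta(x)-\Theta(y))}{|x-y|^{n+2s}}\,dy ,
\end{equation}
and the left side vanishes. Since $W\in C^s$ and $\Theta$ is smooth, the integral is continuous up to the boundary. At $x_0$ its integrand has a fixed sign.
\end{proof}

\section{Small orders in dimension seven}\label{sec:seven}
Here $n=7$, $k=3$, $s\le1/4$, and constants are independent of $s$. With $\omega_6=|\Sph^6|$ we have $c_{7,s}\omega_6=2s+O(s^2)$. Let $m(\theta)$ be the fraction of $\Sph^6$ occupied by $C_\theta$, and define $\theta_0$ by $m(\theta_0)=1/2$. For a function $f$ let $\bar f(x,\rho)$ be its mean on $\partial B_\rho(x)$. For a set $E$ asymptotic to $C_{\theta_0}$ and a smooth point $x\in\partial E$ put
\[
 \cH[E](x)=\int_0^\infty\Big(\frac12-\overline{\one_E}(x,\rho)\Big)\frac{d\rho}\rho .
\]
This is invariant under dilations, so it takes a constant value $\cH_0$ on $\partial C_{\theta_0}\setminus\{0\}$. Let
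\[
 \Omega^\pm_\theta=\big\{|x|^2(|x|^2\sin^2\theta-|Y|^2)\pm1>0\big\}.
\]
Palatucci proved that for some $c_0>0$,
\begin{equation}\label{eq:input}
 \pm\big(\cH[\Omega^\pm_{\theta_0}](x)-\cH_0\big)\ge c_0|x|^{-4}\qquad\text{on }\partial\Omega^\pm_{\theta_0}.
\end{equation}
In his notation $B=\sin^2\theta_0$, the difference in parentheses is $\frac12D_4(0,B,v)$, and $v-B=\pm|x|^{-4}$. The quotient $D_4(0,B,v)/(v-B)$ is continuous and positive on $[0,1]$ by \cite[proof of Proposition~2.2, Proposition~5.1, Lemma~5.2 and Proposition~5.4]{Pal}.

We shall use an elementary estimate. If $F$ has a directional derivative bounded below in $B_\rho$ and $|\tilde F-F|\le h$ there, then integration along that direction gives
\begin{equation}\label{eq:osc}
 \int_{B_\rho}|u(\tilde F)-u(F)|\le C\rho^6h\operatorname{Var}(u),
\end{equation}
with the total variation of $u$ taken on the relevant range.

\subsection*{The cone solution}
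\begin{lemma}\label{lem:cone7}
For small $s$ there is $\theta_s=\theta_0+O(s)$ with $\mu(\theta_s)=0$. Normalize the cone solution to have boundary coefficient one, and write $U=|x|^su(F_0)$ with $F_0=\theta_s-\alpha$. Then
\[
 u(t)=t_+^s(1+O(s)),\qquad |\nabla^jU|\le Cs\,d^{s-j}\quad(j=1,2).
\]
\end{lemma}
\begin{proof}
For $\theta$ near $\theta_0$ let $q=|x|\sin^2\theta-|Y|^2/|x|$ and $W=q_+^s$. Fix $x\in C_\theta\cap\Sph^6$, and let $q_1$ be the tangent affine function of $q$ at $x$. Its gradient is bounded below. Since $L(q_1)_+^s(x)=0$,
\[
 LW(x)=c_{7,s}\int\big((q_1)_+^s-q_+^s\big)(x+z)\,|z|^{-7-2s}dz .
\]
The region $|z|\le1$ contributes $O(s)$, by \eqref{eq:osc} with $h=C\rho^2$. For $\rho\ge1$ the mean of the bracket on $|z|=\rho$ is $\rho^s(\frac12-m(\theta)+O(s)+O(1/\rho))$. Thus
\[
 LW(x)=1-2m(\theta)+O(s).
\]
Pairing with the first eigenfunction shows that $\mu$ changes sign within $O(s)$ of $\theta_0$. At a zero $\theta_s$ we have $|LW|\le Cs$ on $C_{\theta_s}\cap\Sph^6$.

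Keep only $|y|\ge2$ in Lemma~\ref{lem:ratio}. The radial integral supplies a factor $1/s$, so at both extrema $\int_{\Sph^6}W|\Theta(x_0)-\Theta|\le Cs\,\Theta(x_0)$. Adding the two inequalities gives $\max\Theta-\min\Theta\le Cs\max\Theta$. This proves the first assertion.

For the second, differentiate the Poisson formula of the ball $B_{d(x)}(x)$ at its center, as in \cite{BKN}. The Poisson kernel has a prefactor $O(s)$, and $U(x+z)\le C|z|^s$ for $|z|\ge d(x)$.
\end{proof}

Extend $u$ by the constant $u(\theta_s)$ beyond $\theta_s$. The lemma shows that $\operatorname{Var}(u)\le C$, that $u'$ converges weakly to a Dirac mass at zero as $s\to0$, and that $\int_{B_\rho}|\nabla U|\le C\rho^{6+s}$.

\subsection*{The quartic leaves}
Fix a sign and write $\Omega=\Omega^\pm_{\theta_s}$. For large $|x|$ this set is $\{\alpha<\theta^\pm(|x|)\}$, where $\sin^2\theta^\pm=\sin^2\theta_s\pm|x|^{-4}$. Take a cutoff $\chi(\alpha)$ equal to one near $\theta_0$ and to zero near $0$ and $\pi/2$. For large $|x|$ put
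\[
 F=F_0+\chi(\alpha)\big(\theta^\pm(|x|)-\theta_s\big).
\]
Join this, by a fixed radial cutoff, to the quartic polynomial that defines $\Omega$. Then $F$ is Lipschitz and $\Omega=\{F>0\}$. For a small $\delta_0$, it is smooth on $\{|F|\le2\delta_0\}$ with nonzero gradient.

Put $R=\max\{1,|x|\}$ and $\eps=R^{-4}$. Let $a=1/|\nabla F|$ on $\{|F|\le\delta_0\}$ and $a=R$ on $\{|F|\ge2\delta_0\}$, interpolating by a cutoff in $F$. At infinity $a=|x|(1+O(|x|^{-8}))$, with the corresponding derivative bounds. Set
\[
 V=a^su(F).
\]
Its boundary coefficient equals one.

For $x\in\Omega$ let $p$ be the point with the same block directions as $x$, with $|p|=a(x)$ and $F_0(p)=\min\{F(x),\theta_s\}$. An undefined block direction is chosen arbitrarily. Then $U(p)=V(x)$ and $|p-x|\le CR\eps$. Subtracting $LU(p)=0$ gives
\begin{equation}\label{eq:I}
 LV(x)=c_{7,s}\omega_6R^{-4-s}I_s(x),\qquad
 I_s(x)=\frac1{\omega_6\eps R^s}\int\frac{U(p+Rz)-V(x+Rz)}{|z|^{7+2s}}\,dz .
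\end{equation}

\begin{lemma}\label{lem:I}
One has $|I_s|\le C$ in $\Omega$. There is $\delta_1>0$ such that, for small $s$, $\pm I_s\ge\frac34c_0$ on $\{0<F\le\delta_1\}$.
\end{lemma}
\begin{proof}
\emph{A uniform majorant.} For a radial function $k$ supported in $B_\rho$ with $|k|\le1$, we claim that
\begin{equation}\label{eq:major}
 \frac1{\eps R^s}\Big|\int\big(U(p+Rz)-V(x+Rz)\big)k(z)\,dz\Big|\le C\min\{\rho^8,\rho^{6+s}\}.
\end{equation}
Suppose first that $\rho$ is bounded below. Insert $U(x+Rz)$ and use
\[
 |p-x|\le CR\eps,\qquad \int_{B_t}|\nabla U|\le Ct^{6+s},\qquad \int_{B_t}|U-V|\le Ct^{3+s}\quad(t\ge1).
\]
The last bound follows from $F-F_0=O(|x|^{-4})$ and $\operatorname{Var}(u)\le C$.

Let now $\rho$ be small and $F(x)\le\delta_0/2$. Then $|\nabla F(x)|=|\nabla F_0(p)|$, so there is an orthogonal map $O=\mathrm{Id}+O(\eps)$ with $\nabla F(x)=O^T\nabla F_0(p)$. We may replace $U(p+Rz)$ by $U(p+ROz)$, since $k$ is radial. We have
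\[
 |F_0(p+ROz)-F(x+Rz)|\le C\eps|z|^2,\qquad \big||p+ROz|^s-a(x+Rz)^s\big|\le C\eps R^s|z| ,
\]
and \eqref{eq:osc} gives the claim. If instead $F(x)>\delta_0/2$, the bracket in \eqref{eq:major} vanishes at $z=0$ and has Lipschitz constant at most $C\eps R^s$ near it. This follows from the derivative bounds of Lemma~\ref{lem:cone7}; for large $|x|$ recall that $V=U$ near the axis. This proves \eqref{eq:major}, and summing over dyadic annuli gives $|I_s|\le C$.

The definition of $I_s$ and the bound \eqref{eq:major} also make sense at $s=0$, with $u=\one_{(0,\infty)}$ and $x\in\partial\Omega^\pm_{\theta_0}$. In that case \eqref{eq:input} says that $\pm I_0\ge c_0$.

\emph{The limit.} Let $s_j\to0$ and $F(x_j)\to0$, with all $x_j$ on a fixed meridian. It suffices to show that $\liminf\pm I_{s_j}(x_j)\ge c_0$. By \eqref{eq:major} we can pass to the limit separately in each piece $k$ of a smooth dyadic decomposition of the kernel. If $x_j\to x$, dominated convergence gives the limit $I_0(x)$.

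Suppose that $R_j\to\infty$. Then $x_j/R_j$ tends to a point $\xi\in\partial C_{\theta_0}$. Dropping the index, the piece corresponding to $k$ is
\[
 \frac1\eps\int U(y)\big[k(y-p/R)-k(y-x/R)\big]dy+\frac1\eps\int\big[U(y)-R^{-s}V(Ry)\big]k(y-x/R)\,dy .
\]
Let $\beta=1/\sin2\theta_0$, and let $\nu$ be the outer normal of $C_{\theta_0}$. In the first integral, $(p-x)/(\eps R)\to\mp\beta\nu_\xi$ and $U\to\one_{C_{\theta_0}}$. In the second, the angular shift at radius $R|y|$ is $\pm\beta\eps|y|^{-4}(1+o(1))$, and $u'$ tends to a Dirac mass. A ball $|y|\le t$ contributes $O(t^3)$ to that term. The sum therefore tends to
\[
 \pm\beta\int_{\partial C_{\theta_0}}\big(\nu_\xi\cdot\nu_y-|y|^{-3}\big)k(y-\xi)\,d\mathcal H^6(y).
\]
The same computation applies with $s=0$ and points tending to infinity on $\partial\Omega^\pm_{\theta_0}$. Hence $I_{s_j}(x_j)$ has the same limit as $I_0$ at infinity, and the assertion follows.
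\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:seven}]
For a large constant $N$ put
\[
 \psi=\pm R^{-4}\big(N\min\{F_+,\delta_1\}-c_0/2\big),\qquad V^\pm=V(1+s\psi).
\]
We apply the product rule \eqref{eq:product} to $V\psi$. Since $|\psi|\le CR^{-4}$, $|\nabla\psi|\le CR^{-5}$, and $|y|^{-4}$ is locally integrable in $\R^7$,
\[
 c_{7,s}\int\frac{V(y)(\psi(x)-\psi(y))}{|x-y|^{7+2s}}\,dy
 =\psi(x)\,c_{7,s}\int_{|z|>R}\frac{V(x+z)}{|z|^{7+2s}}\,dz+O(sR^{-4-s}).
\]
For $\rho\ge1$ we have $\bar V(x,R\rho)=(R\rho)^s(\frac12+O(s)+O(1/\rho))$. The factor multiplying $\psi(x)$ is thus $R^{-s}(1+O(s))$. With \eqref{eq:I} we obtain
\[
 LV^\pm=2sR^{-4-s}\big(I_s+\tfrac12R^4\psi+O(s)\big)\qquad\text{in }\Omega .
\]
By Lemma~\ref{lem:I}, choosing first $N$ large and then $s$ small gives $\pm LV^\pm\ge csR^{-4-s}$ throughout $\Omega$. The boundary coefficient is $1\mp sc_0R^{-4}/2$. Thus $V^+$ is a strict supersolution and $V^-$ a strict subsolution in $\R^7$.

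It remains to order them. For large $|x|$ we have $\pm(F-F_0)\ge0$ and $F-F_0\to0$. Since $u(t)/t^s$ is continuous and positive up to $t=0$, for each $\epsilon>0$ we get
\[
 V^+\ge(1-\epsilon)U,\qquad V^-\le(1+\epsilon)U
\]
outside a large ball. The comparison principle, in $C_{\theta_s}$ and in $\Omega^-_{\theta_s}$ respectively, extends both inequalities inside the ball. Hence $V^-\le U\le V^+$. Proposition~\ref{prop:slide} applies with $\overline V=V^+$ and $V^1=V^2=V^-$.
\end{proof}

\section{Preliminary estimates in high dimension}\label{sec:prelim}
From now on $s\in(0,1)$ is fixed, $n=m+1$ is large, and constants are independent of $m$. Put $\delta=m^{-1/2}$, $r=|x'|$ and $\zeta=\sqrt m\,x_n$. We regard axially symmetric functions as functions of $(r,\zeta)$.

Let $(g',g_0)$ be a standard Gaussian vector in $\R^m\times\R$, and write $h=\delta\sigma g'=(h_1,h_\perp)$. By subordination,
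\[
 \cL V(x)=\int_0^\infty\Big(V(r,\zeta)-\E\,V\big(|x'+h|,\zeta+\sigma g_0\big)\Big)\frac{d\sigma}{\sigma^{1+2s}}
\]
is a positive multiple of $LV(x)$. We always take $x'=re_1$.

The letter $M$ denotes a random variable, changing from line to line, whose moments of any fixed order are bounded uniformly in $\sigma$, $x$ and large $m$. With $\varrho=\max\{|h_\perp|,\frac12-|h_1|\}$ we have
\begin{equation}\label{eq:moments}
 |h_1|\le\delta\sigma M,\qquad |h|\le\sigma M,\qquad |e_1+h|^{-1}\le\varrho^{-1}\le M/(1+\sigma).
\end{equation}
For the last bound, $\sigma/|h_\perp|$ has bounded moments. When $\sigma\le1$, use also the independence of $h_1$ and $\mathbb P(|h_1|>1/4)\le C_p\sigma^p$. Since $|x'|^{2-m}$ is superharmonic in $\R^m$, for $r'<r$ we have
\begin{equation}\label{eq:inward}
 \mathbb P(|x'+h|\le r')\le\min\big\{(r'/r)^{m-2},\ 3\delta^4\sigma^4(r-r')^{-4}\big\}.
\end{equation}

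Finally, let $q_1$ be a Gaussian variable with mean at least $c$ or standard deviation at least $c\sigma$, and let $|q-q_1|\le\sigma^2M$. The inequality $|q_+^s-(q_1)_+^s|\le|q-q_1|\,|q_1|^{s-1}$ and H\"older's inequality give
\begin{equation}\label{eq:tangent}
 \E\,|q_+^s-(q_1)_+^s|\le C\sigma^{1+s}\qquad(\sigma\le1).
\end{equation}

\begin{lemma}\label{lem:conem}
For large $m$ there are $\tau\in[c,C]$ and a cone solution $U=r^su(\zeta/r)$ in $\{|\zeta|<\tau r\}$, with $\max u=1$, such that $U$ is nondecreasing in $r$ and
\begin{equation}\label{eq:Ubounds}
 c(\tau r-|\zeta|)_+^s\le U\le C(\tau r-|\zeta|)_+^s,\qquad |U(r,\zeta)-U(r,\zeta')|\le C|\zeta-\zeta'|^s .
\end{equation}
\end{lemma}
\begin{proof}
We evaluate $\cL$ at $r=1$ and write $R=|e_1+h|$.

\emph{The aperture.} Take a cutoff $f\in C_c^\infty(-1,1)$ equal to one on $[-\frac12,\frac12]$, and put $W=r^sf(\zeta/(\tau r))$ with $\tau\ge1$. Taylor's formula and \eqref{eq:moments} give $\cL W\le C$. Also $\cL r^s\le-c$, because $\E R^s\ge1$ for all $\sigma$ and $\E R^s\ge1+c$ for $1\le\sigma\le2$.

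If $|\zeta|\le\tau/4$, then $W(R,\zeta+\sigma g_0)=R^s$ unless $R<3/4$ or $|\sigma g_0|>\tau R/6$. By \eqref{eq:inward} and \eqref{eq:moments}, at such points
\[
 \cL W\le-c+C\tau^{-2}+o(1)\qquad\text{as }m\to\infty .
\]
On the unit sphere $\zeta/r$ has mean square $m/(m-2)$, and $W\cL W$ is homogeneous of degree zero. Its spherical mean is therefore negative for a fixed large $\tau$. Hence $\mu$ vanishes at some $\tau\le C$.

At a maximum point of $u$ we have $\E U\le\E[R^s\min\{1,\tau R/\sigma\}]$. Thus $1-\E U$ is at least $-\min\{\sigma^2,C\sigma^s\}$ for all $\sigma$, and at least $1/2$ for $C\tau\le\sigma\le1$. If $\tau$ were small, this would contradict $\cL U=0$. So $\tau\ge c$.

\emph{The upper bound.} Let $q=(\tau^2r^2-\zeta^2)/r$ and $W=q_+^s$. Comparing $q$ with its tangent affine function in \eqref{eq:tangent} gives $|\cL W|\le C$ for $|\zeta|<\tau$. It also gives $\E W\ge c\sigma^s$ for small $\sigma$. Apply Lemma~\ref{lem:ratio} at the maximum of $\Theta=U/W$, keeping only $\sigma>\sigma_0$. We obtain
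\[
 (c\sigma_0^{-s}-C)\max\Theta\le\int_{\sigma_0}^\infty\E U\,\sigma^{-1-2s}d\sigma\le C(\sigma_0).
\]
A small fixed $\sigma_0$ gives $\Theta\le C$.

\emph{Continuity and monotonicity.} A bounded continuous $\phi\ge0$ that vanishes on an open cone and satisfies $L\phi\le0$ on $\{\phi>0\}$ is identically zero. Indeed, the Poisson formula of a large ball centered at $x$ gives $\phi(x)\le(1-c')\sup\phi$, with $c'>0$ independent of $x$.

Apply this first to $\phi=(U(r,\zeta+t)-U(r,\zeta)-C|t|^s)_+$. It vanishes outside the cone by the upper bound, and it is bounded since $U\in C^s(\R^n)$. This gives the H\"older estimate in \eqref{eq:Ubounds}.

Next let $x^t$ be the reflection of $x$ in $\{x_1=t\}$, $t>0$. Put $a(x)=U(x^t)-U(x)$ and $\phi=a_+\one_{\{x_1>t\}}$. This function is bounded, and it vanishes outside the cone because $|(x^t)'|\le|x'|$ for $x_1>t$. Where $\phi>0$ we have $La=0$. With $K(z)=c_{n,s}|z|^{-n-2s}$, the antisymmetry of $a$ gives
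\[
 L\phi(x)=-\int_{\{y_1>t\}}\Big(a_-(y)\big[K(x-y)-K(x-y^t)\big]+a_+(y)K(x-y^t)\Big)dy\le0 .
\]
Thus $\phi=0$ for every $t>0$, and $U$ is nondecreasing in $r$.

\emph{The lower bound.} The H\"older estimate and $\max u=1$ give $\E U\ge c$ for $1\le\sigma\le2$. Lemma~\ref{lem:ratio} at the minimum of $\Theta$, restricted to this range, yields $c\le C\min\Theta$.
\end{proof}

Let $u_*=\lim_{t\uparrow\tau}u(t)/(\tau-t)^s$. The boundary coefficient of $U$ is $\kappa_m=u_*(m+\tau^2)^{s/2}\le Cm^{s/2}$. We shall divide all functions by $\kappa_m$ at the end. Until then, boundary coefficients are compared with $\kappa_m$.

\section{The barriers on the two sides of the cone}\label{sec:sides}
\subsection*{Changing the speed of the radial variable}
Let $\Phi$ be smooth and positive on $[0,\infty)$ and independent of $m$. Suppose that $\psi(T)=\Phi(T)-T$ satisfies $|\psi^{(k)}|\le C(1+T)^{-1-k}$ for $k\le2$. Put
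\[
 w(r)=\sqrt{\Phi(r^2)},\qquad V(r,\zeta)=U(w(r),\zeta).
\]
The boundary coefficient of $V$ is
\begin{equation}\label{eq:coef}
 u_*\big(m+\tau^2w'(r)^2\big)^{s/2}.
\end{equation}

\begin{lemma}\label{lem:sign}
Suppose that $\pm\psi'(T)\le-c(1+T)^{-2}$ for $T\ge r_*^2$. Then, for large $m$,
\[
 \pm\cL V\ge c'(1+r)^{-4-s}\qquad\text{on }\{V>0,\ r\ge r_*\}.
\]
\end{lemma}
\begin{proof}
Fix such a point and put $\eps=(1+r)^{-4}$. Note that $w=w(r)\asymp1+r$. We divide lengths by $w$, so that the vertical coordinate, still called $\zeta$, satisfies $|\zeta|<\tau$.

\emph{Smoothing in the vertical direction.} Let $f(\sigma,\ell,\zeta)=\E\,U(e^\ell,\zeta+\sigma g_0)$. Lemma~\ref{lem:conem} gives
\[
 0\le f\le e^{s\ell},\qquad f_\ell\ge0,\qquad |\partial_\zeta^kf|\le C_k\sigma^{s-k}\quad(k\ge1).
\]
By the heat equation $\sigma f_\sigma=\sigma^2f_{\zeta\zeta}$, so homogeneity reads $f_\ell=(s-\zeta\partial_\zeta-\sigma^2\partial_\zeta^2)f$. Using this identity twice, we find
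\begin{equation}\label{eq:f}
 |f_\ell|+|f_{\ell\ell}-\zeta^2f_{\zeta\zeta}|\le C\big(e^{s\ell}+\sigma^{s-1}+\sigma^s\big).
\end{equation}

\emph{The interpolation.} Define
\[
 \ell_0(h)=\log|e_1+h|,\qquad \ell_1(h)=\log\frac{w(|x'+w(r)h|)}{w(r)},\qquad
 \dot\ell=\ell_1-\ell_0,\qquad \ell_t=\ell_0+t\dot\ell ,
\]
and, for $0\le t\le1$,
\[
 E(t,\sigma)=\E f(\sigma,\ell_t(h),\zeta),\qquad D(t)=\int_0^\infty\big(E(t,\sigma)-U(1,\zeta)\big)\frac{d\sigma}{\sigma^{1+2s}} .
\]
The integral converges, since $U$ is smooth near $(1,\zeta)$ and $E\le C(1+\sigma)^s$. We have $D(0)=0$ and $D(1)=-w^s\cL V(x)$. Moreover $\nabla\ell_t(0)=b_te_1$, where $b_t=1+t\dot b$ and $\dot b=w'(r)-1=O(\eps)$.

For $k=1,2$, on the segment from $(0,h_\perp)$ to $h$,
\begin{equation}\label{eq:ell}
 |\nabla^k\ell_t|+\eps^{-1}|\nabla^k\dot\ell|\le C\varrho^{-k}(1+\varrho^{-4}),
\end{equation}
and on the segment from $0$ to $(0,h_\perp)$ the left side is bounded. For bounded $r$ this is immediate. For large $r$ put $\bar r=r/w=1+O(\eps)$ and write
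\[
 \ell_1=\log|\bar re_1+h|+\tfrac12\log\big(1+\psi(T)/T\big),\qquad T=w^2|\bar re_1+h|^2 .
\]
The derivatives of order $k$ of the last term are at most $C\eps|\bar re_1+h|^{-4-k}$. Since $|\lambda e_1+h|\ge\varrho$ for $|\lambda-1|\le1/4$, we obtain \eqref{eq:ell}.

We separate the main term of $\partial_tE=\E[f_\ell\,\dot\ell(h)]$ by setting
\[
 G(t,\sigma)=\E\big[f_\ell\,\dot\ell(0,h_\perp)\big],\qquad
 \dot\ell(0,h_\perp)=\frac12\log\Big(1+\frac{\psi(r^2+w^2|h_\perp|^2)-\psi(r^2)}{w^2(1+|h_\perp|^2)}\Big),
\]
where $f_\ell$ is evaluated at $\ell_t(h)$. By hypothesis $\mp G\ge0$. For $1\le\sigma\le2$, with probability at least $1/2$ we have $|h_1|\le1/4$ and $1/2\le|h_\perp|\le3$. On this event $\mp\dot\ell(0,h_\perp)\ge c\eps$. Also $f_\ell\ge c$ there, because $\partial_rU\ge0$ and $\int\partial_rU\,d\zeta=(1+s)r^s\int u$. Hence
\begin{equation}\label{eq:gain}
 \mp\int_0^\infty G(t,\sigma)\,\sigma^{-1-2s}d\sigma\ge c\eps .
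\end{equation}

\emph{The remainder.} Let $\sigma\le1$. By \eqref{eq:moments} and \eqref{eq:ell},
\begin{gather*}
 \dot\ell(h)-\dot\ell(0,h_\perp)=\dot b\,h_1+O(\delta\eps\sigma^2M),\\
 h\cdot\nabla\ell_t=b_th_1+O(\sigma^2M),\qquad \partial_1\ell_t=b_t+O(\sigma M).
\end{gather*}
Gaussian integration by parts and \eqref{eq:f} give
\[
 \E[h_1f_\ell]=\delta^2\sigma^2\,\E[f_{\ell\ell}\,\partial_1\ell_t]
 =\delta^2b_t\zeta^2\sigma^2\,\E f_{\zeta\zeta}+O(\delta^2\sigma^{1+s}).
\]
Consequently
\begin{align*}
 \partial_tE-G&=\delta^2\dot b\,b_t\zeta^2\,\sigma^2\E f_{\zeta\zeta}+O(\delta\eps\sigma^{1+s}),\\
 \sigma\partial_\sigma E&=(1+\delta^2b_t^2\zeta^2)\,\sigma^2\E f_{\zeta\zeta}+O(\sigma^{1+s}).
\end{align*}
The term $\sigma^2\E f_{\zeta\zeta}$ is too singular to be estimated, but we can eliminate it. With $\kappa(t)=\delta^2\dot b\,b_t\zeta^2/(1+\delta^2b_t^2\zeta^2)=O(\delta^2\eps)$ we get
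\begin{equation}\label{eq:transport}
 \partial_tE=\kappa(t)\,\sigma\partial_\sigma E+G+O\big(\delta\eps\min\{\sigma^{1+s},\sigma^s\}\big).
\end{equation}
This also holds for $\sigma\ge1$. There \eqref{eq:moments}, \eqref{eq:f} and \eqref{eq:ell} give
\[
 |\dot\ell(h)-\dot\ell(0,h_\perp)|\le\delta\eps M,\qquad |f_\ell|\le\sigma^sM,\qquad |\sigma\partial_\sigma E|\le C\sigma^s .
\]

Multiply \eqref{eq:transport} by $\sigma^{-1-2s}$ and integrate by parts in $\sigma$. The boundary terms vanish, and
\[
 D'(t)=2s\kappa(t)D(t)+\int_0^\infty G\,\sigma^{-1-2s}d\sigma+O(\delta\eps).
\]
By \eqref{eq:gain} and $D(0)=0$ we conclude that $\mp D(1)\ge c\eps$ for large $m$.
\end{proof}

\subsection*{Closing the subsolution}
The lemma requires $w>0$, whereas the subsolution must vanish near the origin. We cut it off where it is very thin, and cover the cut with an explicit function.

\begin{lemma}\label{lem:tip}
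For large $m$ there is $\underline V\le U$ such that $\underline V/\kappa_m$ satisfies condition (2) of Proposition~\ref{prop:slide}, and $\underline V_\lambda\to U$ almost everywhere as $\lambda\to0$.
\end{lemma}
\begin{proof}
\emph{An explicit cap.} On $\R^2$ put $q(\rho,\zeta)=\tanh\rho-\zeta^2$. Then $|\nabla q|\ge1$ on $\{q=0\}$, and $q+|\nabla q|\ge c$ on $\{q>0\}$. By \eqref{eq:tangent}, the planar fractional Laplacian of $q_+^s$ is bounded above on $\{q>0\}$.

For constants $A,\eta,\Delta$ to be chosen, let $r_j=2-(4-j)\Delta$ for $0\le j\le3$, and put
\[
 W=A\eta^s\,q\big(\sqrt m(r-r_0)/\eta,\ \zeta/\eta\big)_+^s .
\]
Its boundary coefficient is at least $Am^{s/2}$. We fix $A$, independently of $m$, so that this exceeds $\kappa_m$. Since $q$ increases in $\rho$ and $|x'+h|\ge r+h_1$, the planar bound gives
\[
 \cL W\le C\eta^{-s}\qquad\text{on }\{W>0\}.
\]

By \eqref{eq:Ubounds} there is $c_1>0$ with $U>2c_1$ on $\{r\ge1,\ |\zeta|\le2c_1\}$. Fix $\eta\le c_1/2$ with $A\eta^s\le c_1$. Let $0\le B\le c_1$ be smooth, supported in $\{2<r<4,\ |\zeta|<2c_1\}$, and equal to $c_1$ on $\{2+\Delta\le r\le3,\ |\zeta|\le c_1\}$.

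Take a point of $\{W>0,\ r<2\}$ and $25\Delta\le\sigma^2\le50\Delta$. As $m\to\infty$, the variable $|x'+h|^2$ concentrates at $r^2+\sigma^2$. For small $\Delta$ and large $m$ we thus have $\E B\ge c_1/2$. Hence $\cL B\le-c\Delta^{-s}$ at this point, with $c$ independent of $\Delta$. We fix $\Delta<1/20$ so small that
\[
 V^2=W+B\quad\text{satisfies}\quad \cL V^2\le-1\quad\text{on }\{V^2>0,\ r<2\}.
\]
Then $V^2$ is a strict subsolution in $\{r<2\}$. It is at most $2c_1$ and is supported in $\{r\ge1,\ |\zeta|\le2c_1\}$, so $V^2\le U$.

\emph{The main part.} Fix $\eta'\in(0,\eta/4)$ with $\tau\eta'\le\eta/2$ for all large $m$ and $(\eta')^s<A(\eta/4)^s$. Choose a smooth positive $\Phi$ with
\[
 \Phi\le(\eta')^2\ \text{ on }[0,r_3^2],\qquad \Phi'>1\ \text{ on }[r_3^2,4],\qquad \Phi(T)=T-1/T\ \text{ for }T\ge4 .
\]
Let $\chi(r)$ be a smooth cutoff equal to zero for $r\le r_1$ and to one for $r\ge r_2$. Put $V^1=\chi(r)U(w(r),\zeta)$. Since $w\le r$ for $r\ge r_1$, we have $V^1\le U$.

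For $r\ge r_3$ we have $w'=r\Phi'/w>1$, so the coefficient \eqref{eq:coef} exceeds $\kappa_m$. By \eqref{eq:inward}, the cutoff changes $\cL V^1$ on this region by at most
\[
 C\int_0^\infty\min\{(r_2/r)^{m-2},\sigma^4\}\,\sigma^{-1-2s}d\sigma\le C(r_2/r)^{(m-2)/2}=o(1)(1+r)^{-4-s}
\]
as $m\to\infty$. Lemma~\ref{lem:sign} shows that $V^1$ is a strict subsolution in $\{r>r_3\}$.

\emph{The overlap.} On $\supp V^1\cap\{r\le r_3\}$ we have $r\ge r_1$ and $|\zeta|\le\eta/2$. For large $m$, it follows that $V^1\le(\eta')^s<A(\eta/4)^s\le W$ there. On $\supp V^2\cap\{r\ge2\}$ we have $w\ge1$, and hence $V^2\le2c_1<V^1$. Therefore, for $\underline V=\max\{V^1,V^2\}$,
\[
 K_1\subset\{r>r_3\},\qquad K_2\subset\{r<2\}.
\]
Finally $V^1_\lambda\to U$ off the axis, because $w(r)/r\to1$ at infinity, and $V^1_\lambda\le\underline V_\lambda\le U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:all}]
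Take $\Phi(T)=T+(1+T)^{-1}$ and $\overline V=U(w(r),\zeta)$. Then $w>r$ and $0\le w'<1$. Thus $\overline V\ge U$, $\overline V(0)>0$ and $\overline V_\lambda\to U$. By \eqref{eq:coef} and Lemma~\ref{lem:sign} with $r_*=0$, the function $\overline V/\kappa_m$ is a strict supersolution in $\R^n$ for large $m$. Lemma~\ref{lem:tip} supplies the barrier from below. Proposition~\ref{prop:slide} shows that $U/\kappa_m$ is a minimizer. Its positivity set is $\{|x_n|<\tau m^{-1/2}|x'|\}$.
\end{proof}

\appendix
\section{Two facts near a smooth free boundary}
Let $V$, $\Omega$ and $K\subset\cO$ be as in Lemma~\ref{lem:local}. Off $\partial\Omega$, the distribution $LV$ is a function bounded locally in $\cO$ by $Cd^{-s}$.

\begin{lemma}\label{lem:pair}
For bounded $\varphi\in H^s$ supported in $K$ one has $\langle V,\varphi\rangle=\int\varphi\,LV$.
\end{lemma}
\begin{proof}
By mollification we may take $\varphi\in C_c^\infty(\cO)$. Let $\eta_\epsilon$ be a cutoff equal to one on $\{d\le\epsilon\}$ and supported in $\{d\le2\epsilon\}$. The identity holds for $\varphi(1-\eta_\epsilon)$. Near $\supp\varphi$ we have $V\le Cd^s$ and $|L(\varphi\eta_\epsilon)|\le C\epsilon(\epsilon+d)^{-1-2s}$. Away from it, $|L(\varphi\eta_\epsilon)|\le C\epsilon(1+|x|)^{-n-2s}$. Hence $\langle V,\varphi\eta_\epsilon\rangle=O(\epsilon^{1-s})$, and we let $\epsilon\to0$.
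\end{proof}

\begin{lemma}\label{lem:slice}
For every $\epsilon>0$ there is a cutoff $\eta$, supported in a Fermi collar of $\partial\Omega$ and equal to one near $K\cap\partial\Omega$, such that for all $\varphi\in H^s(\R^n)$,
\[
 \int_{\partial\Omega}\big[(\eta\varphi)(\cdot,p)\big]^2dp\le(1+\epsilon)[\varphi]^2+C_\epsilon\|\varphi\|_2^2 .
\]
The seminorm on the left is the one-dimensional one along the normal lines.
\end{lemma}
\begin{proof}
Take smooth functions $\eta_j=\eta_0(t)\chi_j(p)$, supported in small Fermi charts, such that $\eta^2=\sum_j\eta_j^2$ is at most one and equals one near $K\cap\partial\Omega$. We arrange that $\eta$ and $\sqrt{1-\eta^2}$ are smooth. The localization formula \cite{LY} gives $\sum_j[\eta_j\varphi]^2\le[\varphi]^2+C\|\varphi\|_2^2$.

On small charts the Fermi map is as close to an isometry as we wish. Flattening therefore increases $[\eta_j\varphi]^2$ by at most a factor $1+\epsilon$ and a multiple of $\|\eta_j\varphi\|_2^2$. In flat coordinates, Plancherel's theorem and $|\xi_1|^{2s}\le|\xi|^{2s}$ bound the integrated one-dimensional seminorms by the full seminorm. On each normal line the $\chi_j$ are constant, so the one-dimensional terms add up to $[\eta\varphi]^2$.
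\end{proof}

\section*{AI methodology}
The arguments and the text were produced by an AI language model, starting from \cite{Pal}. No computer calculation is used in the proofs.

\begin{thebibliography}{99}\small
\bibitem{AR} N. Abatangelo, X. Ros-Oton, Obstacle problems for integro-differential operators: higher regularity of free boundaries, \emph{Adv. Math.} 360 (2020).
\bibitem{AC} H. W. Alt, L. Caffarelli, Existence and regularity for a minimum problem with free boundary, \emph{J. Reine Angew. Math.} 325 (1981).
\bibitem{BKN} K. Bogdan, T. Kulczycki, A. Nowak, Gradient estimates for harmonic and $q$-harmonic functions of symmetric stable processes, \emph{Illinois J. Math.} 46 (2002).
\bibitem{CJK} L. Caffarelli, D. Jerison, C. Kenig, Global energy minimizers for free boundary problems and full regularity in three dimensions, \emph{Contemp. Math.} 350 (2004).
\bibitem{CRSa} L. Caffarelli, J.-M. Roquejoffre, O. Savin, Nonlocal minimal surfaces, \emph{Comm. Pure Appl. Math.} 63 (2010).
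\bibitem{CRSi} L. Caffarelli, J.-M. Roquejoffre, Y. Sire, Variational problems with free boundaries for the fractional Laplacian, \emph{J. Eur. Math. Soc.} 12 (2010).
\bibitem{CS} L. Caffarelli, L. Silvestre, An extension problem related to the fractional Laplacian, \emph{Comm. Partial Differential Equations} 32 (2007).
\bibitem{CW} H. Chen, T. Weth, The Dirichlet problem for the logarithmic Laplacian, \emph{Comm. Partial Differential Equations} 44 (2019).
\bibitem{Dav} B. Davey, Parabolic theory as a high-dimensional limit of elliptic theory, \emph{Arch. Ration. Mech. Anal.} 228 (2018).
\bibitem{DDW} J. D\'avila, M. del Pino, J. Wei, Nonlocal $s$-minimal surfaces and Lawson cones, \emph{J. Differential Geom.} 109 (2018).
\bibitem{dPW} M. del Pino, J. Wei, Minimality of the Simons cone and entire minimal graphs for the fractional perimeter, arXiv:2612.00928.
\bibitem{DJ} D. De Silva, D. Jerison, A singular energy minimizing free boundary, \emph{J. Reine Angew. Math.} 635 (2009).
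\bibitem{DR} D. De Silva, J.-M. Roquejoffre, Regularity in a one-phase free boundary problem for the fractional Laplacian, \emph{Ann. Inst. H. Poincar\'e C} 29 (2012).
\bibitem{DS} D. De Silva, O. Savin, Regularity of Lipschitz free boundaries for the thin one-phase problem, \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem{DSS} D. De Silva, O. Savin, Y. Sire, A one-phase problem for the fractional Laplacian: regularity of flat free boundaries, \emph{Bull. Inst. Math. Acad. Sin.} 9 (2014).
\bibitem{DKP} A. Di Castro, T. Kuusi, G. Palatucci, Local behavior of fractional $p$-minimizers, \emph{Ann. Inst. H. Poincar\'e C} 33 (2016).
\bibitem{EKPSS} M. Engelstein, A. Kauranen, M. Prats, G. Sakellaris, Y. Sire, Minimizers for the thin one-phase free boundary problem, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{FR} X. Fern\'andez-Real, X. Ros-Oton, Stable cones in the thin one-phase problem, \emph{Amer. J. Math.} 146 (2024).
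\bibitem{Gr} G. Grubb, Fractional Laplacians on domains, a development of H\"ormander's theory of $\mu$-transmission pseudodifferential operators, \emph{Adv. Math.} 268 (2015).
\bibitem{JS} D. Jerison, O. Savin, Some remarks on stability of cones for the one-phase free boundary problem, \emph{Geom. Funct. Anal.} 25 (2015).
\bibitem{LY} E. H. Lieb, H.-T. Yau, The stability and instability of relativistic matter, \emph{Comm. Math. Phys.} 118 (1988).
\bibitem{NP} M. Novaga, E. Paolini, Fractional minimality of the Simons cone for $s$ close to $1$, arXiv:2611.32338.
\bibitem{OAI} OpenAI, The critical dimension for one-phase Bernoulli minimizers, preprint (2026), github.com/openai/math.
\bibitem{Pal} G. Palatucci, A singular Lawson cone minimizing the fractional perimeter in dimension seven, arXiv:2611.33496.
\bibitem{Tsi} R. Tsiamis, Stable $s$-minimal cones in $\R^3$ are flat for $s$ close to zero, arXiv:2608.21340.
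\end{thebibliography}

\end{document}
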